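\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Optimal regularity for parabolic nonlocal obstacle problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal regularity in time for the parabolic obstacle problem for $(-\Delta)^s$, $s>\frac12$: the time derivative of the solution is H\"older continuous in $t$ with exponent $\min\{s,\frac1s-1\}$. For $s\ge\frac{\sqrt5-1}{2}$ we prove this estimate with no loss in the exponent, and show that it cannot be improved in dimension $n\ge2$. This confirms an expectation of Figalli, Ros-Oton and Serra. We also prove the optimal $C^{1+s}$ estimate in space for parabolic obstacle problems driven by an arbitrary symmetric stable operator, whose kernel may be a singular measure. That estimate is local, and its proof uses no semiconvexity, no Harnack inequality and no blow-up.
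\end{abstract}

\maketitle

\section{Introduction}

This article concerns the regularity of solutions to the parabolic obstacle problem
\begin{equation}\label{eq:OP}
\min\{\partial_tu+Lu,\,u-\phi\}=0\quad\text{in }\R^n\times(0,\infty),\qquad u(\cdot,0)=\phi .
\end{equation}
Here $\phi$ is a smooth obstacle and $L$ is a symmetric stable operator of order $2s$, $s\in(0,1)$:
\begin{equation}\label{eq:L}
Lu(x)=\mathrm{p.v.}\int_{\R^n}\big(u(x)-u(x+y)\big)\,\nu(dy),\qquad \nu(dy)=\frac{dr}{r^{1+2s}}\,\sigma(d\theta),\quad y=r\theta .
\end{equation}
The even measure $\sigma$ on $\Sp$ is only required to satisfy
\begin{equation}\label{eq:ell}
\sigma(\Sp)\le\Lambda,\qquad \inf_{e\in\Sp}\int_{\Sp}|e\cdot\theta|^2\,\sigma(d\theta)\ge\lambda>0 .
\end{equation}
A constant density gives $(-\Delta)^s$, while a sum of Dirac masses gives $\sum_i(-\partial_{ii})^s$.

\subsection{Background}
The solution of \eqref{eq:OP} is the value of an optimal stopping problem with finite horizon, such as the price of an American option in a jump model. For the stationary problem, the optimal $C^{1+s}$ regularity was obtained in \cite{CSS08} for the fractional Laplacian. It was extended in \cite{CRS17,FRS23} to measures $\sigma$ with a density bounded above and below, and by Ros-Oton and Weidner \cite{RoWe23} to densities in $L^p$ with $p>\frac n{2s}$.

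In the parabolic case, Caffarelli and Figalli \cite{CF13} proved for $L=(-\Delta)^s$ that $u$ is $C^{1+s}$ in space, and left open the optimal regularity in time. Regular free boundary points were studied in \cite{BFR18}. Set $s_*=\frac{\sqrt5-1}{2}$. For densities bounded above and below, the following is known on compact intervals of positive times:
\begin{itemize}
\item[(1)] If $s<\frac12$, then $u$ is $C^{1,1}$ in space and time \cite{RoTo24}.
\item[(2)] If $\frac12\le s<s_*$, then $u$ is $C^{1+s}$ in space and time, and this is optimal \cite{FRS23}.
\item[(3)] If $s\ge s_*$, then $u$ is $C^{1+s}$ in space and $C^{1/s-\eps}$ in time for all $\eps>0$ \cite{FRS23}.
\end{itemize}
Figalli, Ros-Oton and Serra expect the estimate in (3) to be almost optimal. To our knowledge, neither the endpoint estimate nor an obstruction to $C^{1+s}$ regularity in time was known, even for $(-\Delta)^s$. It was therefore unclear whether $s_*$ is a true threshold. Moreover, none of these parabolic results covers singular kernels.

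\subsection{Main results}
Our first two theorems settle the regularity in time for the fractional Laplacian.

\begin{theorem}[Optimal regularity in time]\label{thm:time}
Let $s\in(\frac12,1)$, $L=(-\Delta)^s$, and
\[
\gamma_s=\min\Big\{s,\ \frac1s-1\Big\}.
\]
Let $u$ solve \eqref{eq:OP} with $\|\phi\|_{C^4(\R^n)}<\infty$. Then
\[
|\partial_tu(x,t)-\partial_tu(x,t')|\le C\,\|\phi\|_{C^4(\R^n)}\,|t-t'|^{\gamma_s}\qquad\text{for all }x\in\R^n,\ t,t'\ge0,
\]
where $C$ depends only on $n$ and $s$.
\end{theorem}

Note that $\gamma_s=\frac1s-1$ exactly when $s\ge s_*$. In that range the exponent is sharp.

\begin{theorem}[Optimality]\label{thm:sharp}
Let $n\ge2$, $s\in(\frac12,1)$, $L=(-\Delta)^s$, and $0<t_1<t_2$. There is $\phi\in C^\infty(\R^n)$, bounded together with each of its derivatives, such that the solution of \eqref{eq:OP} satisfies
\[
\sup_{x\in\R^n}\,[\partial_tu(x,\cdot)]_{C^\gamma([t_1,t_2])}=\infty\qquad\text{for every }\gamma>\tfrac1s-1 .
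\]
\end{theorem}

The proof of Theorem \ref{thm:time} needs a local estimate in space, which we prove for every stable operator. We write $Q_r=B_r\times(-r^{2s},0]$, and $\nabla$ is always the gradient in $x$.

\begin{theorem}[Optimal regularity in space]\label{thm:local}
Let $s\in(0,1)$ and let $L$ satisfy \eqref{eq:L}--\eqref{eq:ell}. Let $w$ be bounded and continuous in $\R^n\times[-1,0]$, and let $f\in L^\infty(Q_1)$. Assume that
\begin{equation}\label{eq:loc}
\min\{\partial_tw+Lw-f,\,w\}=0\quad\text{and}\quad\partial_tw\ge0\qquad\text{in }Q_1,
\end{equation}
and that $C_0:=\|\nabla w\|_{L^\infty(\R^n\times(-1,0))}+\|\nabla f\|_{L^\infty(Q_1)}$ is finite. Then
\[
|\nabla w(x,t)-\nabla w(x',t')|\le CC_0\big(|x-x'|^s+|t-t'|^{1/2}\big)\qquad\text{in }Q_{1/2},
\]
where $C$ depends only on $n,s,\lambda,\Lambda$.
\end{theorem}

The exponent is that of the profile $(x\cdot e)_+^{1+s}$. Stationary solutions are included, so the estimate of \cite[Theorem 1.3(i)]{RoWe23} holds with no integrability condition on the kernel. For \eqref{eq:OP} we obtain the following.

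\begin{corollary}\label{cor:global}
Let $s\in(0,1)$, $a=\min\{s,1-s\}$, and let $L$ satisfy \eqref{eq:L}--\eqref{eq:ell}. The solution of \eqref{eq:OP} satisfies, in $\R^n\times[0,\infty)$,
\[
\|\nabla u\|_{C^s_x}+\|\nabla u\|_{C^{1/2}_t}+\|\partial_tu\|_{C_x^{1-s}}+\|\partial_tu\|_{C_t^{a/(2s)}}\le C\|\phi\|_{C^4(\R^n)},
\]
where $C$ depends only on $n,s,\lambda,\Lambda$. In particular, if $s\le\frac12$, then $u$ is $C^{1+s}$ in space and time.
\end{corollary}

For $s<\frac12$ this bound cannot be improved uniformly in time, in spite of (1), because $u(\cdot,t)$ converges to the stationary solution as $t\to\infty$.

Some questions are not answered here. We do not obtain the optimal exponent in time for singular kernels when $s>\frac12$, and we do not study the smoothness of the free boundary. Also, Theorem \ref{thm:sharp} concerns the supremum over $x\in\R^n$. It does not exclude that a given solution is more regular on compact sets.

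\subsection{Difficulties and strategy of proof}

\subsubsection*{Degenerate points}
Let $w=u-\phi$. The exponent $\frac1s-1$ corresponds to quadratic growth of $w$. Compactness arguments lose an $\eps$ at this rate, because quadratic polynomials are blow-ups. No Almgren or Weiss formula is known for $\partial_t+(-\Delta)^s$.

We work on one time slice, where $Lu=\mu-\partial_tu$ and $\mu\ge0$ is supported in the contact set. We follow the Hessian $A(r)$ of $u$ at scale $r$, in the spirit of \cite{ALS13}. As $r$ decreases, $\mu$ increases the trace of $A(r)$. However, to leading order it does not increase a suitable norm of the positive part of $A(r)$, and $\partial_tu$ decreases that norm. A combination of the two quantities is almost monotone, and shows that $w$ grows quadratically as long as $\mu\lesssim r^{2-2s}$ (Proposition \ref{prop:quad}). At the first scale where this bound fails, the contact set contains a ball, and we can bound the speed of the free boundary. Testing against nonnegative quadratic polynomials goes back to Monneau \cite{Mon03}. The use of $(-\Delta)^{1-s}$ on a time slice comes from \cite{CF13}.

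\subsubsection*{Singular kernels}
Under \eqref{eq:ell} the Harnack inequality fails; see the discussion in \cite{RoWe23}. We use instead a decay estimate for subsolutions, in terms of the size of their zero set (Lemma \ref{lem:decay}). Applied to $(\partial_ew)_\pm$, it plays the role that the Alt--Caffarelli--Friedman formula has in \cite{Sha03}. If $|\nabla w|$ is much larger than $r^s$ in $Q_r$, then $w$ is almost one-dimensional, and the contact set contains almost a half-space. The decay estimate then gives back the rate $r^s$, with summable errors.

\subsubsection*{The example}
We let an isolated contact point disappear at a time when the solution is almost stationary. A bound with $\gamma>\frac1s-1$ would make the contact set too thin to be seen by the underlying process.

\subsection{Outline}
Section \ref{sec:prelim} contains the linear tools, and Section \ref{sec:basic} the basic properties of solutions. Theorem \ref{thm:local} and Corollary \ref{cor:global} are proved in Section \ref{sec:space}, Theorem \ref{thm:time} in Section \ref{sec:time}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

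\section{Preliminaries}\label{sec:prelim}

A constant is \emph{universal} if it depends only on $n,s,\lambda,\Lambda$. Unless stated otherwise, $C,c>0$ are universal. We write
\[
\cH=\partial_t+L,\qquad D_hw=\frac{w(\cdot+h,\cdot)-w}{|h|},\qquad Q_r(z)=z+Q_r,\qquad \beta=\frac{5s}{4}.
\]
Suprema of derivatives are essential suprema.

\subsection{Properties of the heat kernel}
Let $X_t$ be the L\'evy process with generator $-L$ and $X_0=0$. Let $p_t$ be its density and $P_t$ its semigroup. The density is even, and $X_t$ has the law of $t^{1/(2s)}X_1$.

\begin{lemma}\label{lem:kernel}
For $0<a<2s$, $t>0$, $\delta\ge0$, $h\in\R^n$, $\eps\in(0,1)$ and $e\in\Sp$,
\begin{gather}
\E|X_t|^a\le C_a\,t^{a/(2s)},\qquad \|\nabla p_t\|_{L^1}\le Ct^{-1/(2s)},\label{eq:mom}\\
\|p_{t+\delta}(\cdot+h)-p_t\|_{L^1}\le C\big(|h|^s+\delta^{1/2}\big)t^{-1/2},\label{eq:TV}\\
\PP\big(X_t\cdot e\le-\eps|X_t|\big)\ge\tfrac12-C\eps^{s/2}.\label{eq:half}
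\end{gather}
\end{lemma}

\begin{proof}
By scaling, let $t=1$. The symbol of $L$ is comparable to $|\xi|^{2s}$. Split $X_1$ into the part with jumps of size at most one and an independent compound Poisson variable. The first has a density in the Schwartz class with universal bounds, as its Fourier transform shows. The second has moments of every order $a<2s$. This gives \eqref{eq:mom}.

Hence $\|p_1(\cdot+h)-p_1\|_{L^1}\le C|h|^s$, and \eqref{eq:TV} follows from $p_{1+\delta}=\E\,p_1(\cdot-X_\delta)$. Finally, $X_1\cdot e$ has a bounded even density, and
\[
\PP(|X_1\cdot e|\le\eps|X_1|)\le\PP(|X_1\cdot e|\le\eps^{1/2})+\PP(|X_1|\ge\eps^{-1/2})\le C\eps^{s/2}.\qedhere
\]
\end{proof}

\subsection{Solution concepts and maximum principles}
All equations are understood in the sense of distributions. Thus the equation in \eqref{eq:loc} means that $w\ge0$ and $\cH w\ge f$ in $Q_1$, and that $\cH w=f$ in $Q_1\cap\{w>0\}$.

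\begin{lemma}\label{lem:sub}
Let $G$ be continuous and bounded above in $\R^n\times[t_1,t_2]$, with $|G|/(1+|x|)^\beta$ bounded. If $\cH G\le K$ in $\{G>0\}$ for some $K\ge0$, then
\[
G_+(\cdot,t')\le P_{t'-t}G_+(\cdot,t)+K(t'-t)\qquad\text{for }t_1\le t<t'\le t_2 .
\]
\end{lemma}

\begin{proof}
Let $F$ be smooth and convex, with $0\le F'\le1$ and $F=0$ on $(-\infty,\eps]$. On a given compact subset of the open strip, the mollifications $G_j$ of $G$ satisfy $\cH F(G_j)\le F'(G_j)\cH G_j\le K$ for large $j$. Letting $j\to\infty$ and then $F\to(\cdot)_+$, we get $\cH G_+\le K$ in the whole strip. Now mollify $G_+$ and differentiate $t\mapsto P_{t'-t}G_+(\cdot,t)$.
\end{proof}

To localize, fix a smooth $\psi\ge0$ with $\psi=0$ in $B_{1/2}$ and $\psi=(1+|x|)^\beta$ outside $B_{3/4}$. Since $\beta<2s$, we have $|L\psi|\le C$. If $|G|\le(1+|x|)^\beta$ and $\cH G\le K$ only in $\{G>0\}\cap\{|x|<\frac34\}$, then Lemma \ref{lem:sub} applies to $G-\psi$, with $K+C$ in place of $K$.

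The next lemma is a parabolic form of the almost positivity argument used in \cite{CRS17} and \cite[Section 5.1]{RoWe23}.

\begin{lemma}\label{lem:pos}
There is a universal $C_*$ with the following property. Let $r,R,\eta>0$, and let $G$ be bounded and continuous in $\R^n\times[-R^{2s},0]$. Assume that
\begin{itemize}
\item[(i)] $\cH G\ge-\eta$ in $Q_R\cap\{G<0\}$,
\item[(ii)] $G\ge-\eta R^{2s}$ in $B_{R+r}\times[-R^{2s},0]$,
\item[(iii)] $\int_{|y|>r}G(x+y,t)\,\nu(dy)\ge C_*\eta$ for all $(x,t)\in Q_R$.
\end{itemize}
Then $G\ge0$ in $Q_{R/2}$.
\end{lemma}

\begin{proof}
By scaling, let $R=1$. Take a smooth $\chi$ with $0\le\chi\le1$, $\chi=0$ in $Q_{1/2}$, and $\chi=1$ outside $Q_{3/4}$. If the conclusion fails, then $F=G+\eta\chi$ has a negative minimum over $\overline{B_{1+r}}\times[-1,0]$. By (ii), it is attained only at points of $\overline{Q_{3/4}}$ where $G<0$. If $G$ is smooth, then at such a point $\partial_tF\le0$ and
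\[
LF\le\int_{|y|>r}\big(F(x,t)-F(x+y,t)\big)\nu(dy)\le-C_*\eta .
\]
But $\cH F\ge-C\eta$ there by (i), a contradiction for large $C_*$. In general, apply this argument to a mollification of $G$ that uses only earlier times. Conditions (i) and (iii) persist near the minimum points.
\end{proof}

\subsection{Decay of subsolutions}
We need an upper bound for the probability that a random walk stays in given sets. For half-lines, it follows from Sparre Andersen's formula \cite[XII.7]{Fel71}.

\begin{lemma}\label{lem:walk}
Let $Y_k=\xi_1+\dots+\xi_k$ with $\xi_i\in\R^n$ independent and identically distributed. Given Borel sets $A_k$, put $\pi_k=\PP(Y_k\in A_k)$, $a_0=1$, and $a_k=\PP(Y_1\in A_1,\dots,Y_k\in A_k)$. Then
\[
\sum_{k=0}^Na_k\le\exp\Big(\sum_{k=1}^N\frac{\pi_k}{k}\Big).
\]
\end{lemma}

\begin{proof}
Fix $m\le N$ and the values of $\xi_1,\dots,\xi_m$. Call a nonempty set $B\subset\{1,\dots,m\}$ admissible if $\sum_{i\in B}\xi_i\in A_{|B|}$. In the free associative algebra on $m$ letters, let $V$ be the span of the words that contain each letter exactly once. Let $V_0\subset V$ be the span of those words in which the letters of some initial segment form a non-admissible set.

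For each $B$, the multilinear Lie polynomials in the letters of $B$ form a space of dimension $(|B|-1)!$. Choose a basis of each of these spaces. Order all basis elements so that those belonging to non-admissible sets come first. By the Poincar\'e--Birkhoff--Witt theorem, the increasing products whose sets partition $\{1,\dots,m\}$ form a basis of $V$; see \cite{Reu93} for both facts. A product with a non-admissible factor begins with such a factor, and so it lies in $V_0$. Therefore
\[
\dim V/V_0\le\sum_{\mathcal P}\ \prod_{B\in\mathcal P}(|B|-1)!\;\mathbf 1_{\{B\text{ admissible}\}},
\]
where $\mathcal P$ runs over the partitions of $\{1,\dots,m\}$.

The left side counts the orderings all of whose initial segments are admissible, so its expectation is $m!\,a_m$. By independence and the exponential formula, the expectation of the right side is $m!$ times the coefficient of $z^m$ in $\exp(\sum_{k\le N}\pi_kz^k/k)$. Divide by $m!$ and sum over $m$.
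\end{proof}

\begin{lemma}\label{lem:decay}
Let $G$ be continuous with $|G|\le(1+|x|)^\beta$ in $\R^n\times[-1,0]$. Assume that $\cH G\le1$ in $\{G>0\}\cap\{|x|<\frac34\}$, and let $q(t)=\PP\big(G(X_t,-t)\le0\big)$. Then
\[
\sup_{Q_r}G_+\le C\exp\Big(-\int_{r^{2s}}^1q(t)\,\frac{dt}t\Big)\qquad\text{for }r\in(0,1].
\]
\end{lemma}

\begin{proof}
We may assume that $r$ is small. Let $V=(G-\psi)_+$ and $(x_0,t_0)\in Q_r$. Put $\delta_0=r^{2s}$ and $N=\lfloor1/(4\delta_0)\rfloor$, and take $\delta\in[\delta_0,2\delta_0]$. We apply Lemma \ref{lem:walk} with
\[
Y_k=X_{k\delta},\qquad A_k=\{y:V(x_0+y,t_0-k\delta)>0\}.
\]
Iterate Lemma \ref{lem:sub} with time step $\delta$, discarding each path once it reaches $\{V=0\}$. Since $a_k$ is nonincreasing, this gives
\[
V(x_0,t_0)\le Ca_N+C\delta\sum_{k<N}a_k\le\frac CN\sum_{k=0}^Na_k\le C\exp\Big(-\sum_{k=1}^N\frac{1-\pi_k}k\Big).
\]
By \eqref{eq:TV}, $1-\pi_k\ge q(k\delta+|t_0|)-Ck^{-1/2}$. Hence $V(x_0,t_0)\le Ce^{-J(\delta)}$, where $J(\delta)=\sum_{k=1}^Nq(k\delta+|t_0|)/k$.

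The mean of $J$ over $[\delta_0,2\delta_0]$ with respect to $d\delta/(\delta\log2)$ equals
\[
\int q(t+|t_0|)\,m(t)\,\frac{dt}t,\qquad m(t)=\frac1{\log2}\sum_{k\le N,\ t/(2\delta_0)\le k\le t/\delta_0}\frac1k .
\]
We have $m(t)\ge1-C\delta_0/t$ on $[\delta_0,N\delta_0]$, and $0\le q\le1$. So this mean is at least $\int_{\delta_0}^1q\,dt/t-C$, and some $\delta$ gives the claim.
\end{proof}

\section{Basic properties of solutions}\label{sec:basic}

\subsection{Semiconvexity}
Assume $\|\phi\|_{C^4}\le1$ and let $f=-L\phi$, so that $\|f\|_{C^2}\le C$. The solution of \eqref{eq:OP} and the function $w=u-\phi$ are given by
\begin{equation}\label{eq:stop}
u(x,t)=\sup_{\tau\le t}\E\,\phi(x+X_\tau),\qquad w(x,t)=\sup_{\tau\le t}\E\int_0^\tau f(x+X_r)\,dr,
\end{equation}
where $\tau$ runs over stopping times. By the theory of optimal stopping \cite[Chapter I]{PeSh06}, the process $r\mapsto u(x+X_r,t-r)$ is a supermartingale. It is a martingale until $(x+X_r,t-r)$ first reaches $\{w=0\}$. In particular $u$ is the least supersolution above $\phi$, and it solves \eqref{eq:OP} in the sense of distributions. By Lemma \ref{lem:sub}, it is the only bounded continuous solution.

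Semiconvexity in time was observed for the fractional Laplacian in \cite{BFR18}.

\begin{lemma}\label{lem:basic}
We have $|u|+|\nabla u|\le C$, $|\nabla w|\le Ct$, $0\le\partial_tu\le C$, $D_x^2u\ge-C\,\mathrm{Id}$, and $\partial_{tt}u\ge-C$.
\end{lemma}

\begin{proof}
All but the last bound are immediate from \eqref{eq:stop}. For the last one, consider
\[
G=2w(\cdot,t)-w(\cdot,t+\delta)-w(\cdot,t-\delta),\qquad t\ge\delta .
\]
Where $G>0$ we have $w>0$, and so $\cH G\le0$. By Lemma \ref{lem:sub}, it suffices to show that $2w(x,\delta)\le w(x,2\delta)+C\delta^2$.

Since $Lf$ is bounded, $f(x+X_r)=m_r+O(r)$ for a martingale $m_r$. Hence, for every stopping time $\tau\le2\delta$,
\[
\E\int_0^\tau f(x+X_r)\,dr=\E[\tau m_\tau]+O(\delta^2).
\]
If $\tau\le\delta$ is a stopping time, so is $2\tau$, and $\E[2\tau\,m_{2\tau}]=2\E[\tau m_\tau]$. The claim follows from \eqref{eq:stop}.
\end{proof}

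\subsection{Estimates for the gradient}
By a \emph{monotone solution in $Q_R$} we mean a function as in Theorem \ref{thm:local}, with $Q_R$ and $\R^n\times[-R^{2s},0]$ in place of $Q_1$ and $\R^n\times[-1,0]$. If $w(x+h,t)>w(x,t)\ge0$, then $w$ solves the linear equation near $(x+h,t)$. This and the symmetric statement give
\begin{equation}\label{eq:Dh}
\cH(\pm D_hw)\le\|\nabla f\|_{L^\infty}\qquad\text{in }\{\pm D_hw>0\}\cap\{|x|<R-|h|\}.
\end{equation}
For $r>0$ and $e\in\Sp$ we set
\[
H(r)=\sup_{Q_r}|\nabla w|,\qquad S_r(e)=\sup_{Q_r}(\partial_ew)_+,
\]
where $Q_r$ is intersected with the domain of $w$.

\begin{proposition}\label{prop:ACF}
Let $w$ be a monotone solution in $Q_1$ with $|\nabla w|\le(1+|x|)^\beta$ and $|\nabla f|\le1$. Let
\[
\kappa(t)=\PP\big(X_t\in B_{1/2},\ w(X_t,-t)=0\big),\qquad\omega(r)=\exp\Big(-\int_{r^{2s}}^1\kappa(t)\frac{dt}t\Big).
\]
Then, for all $r\in(0,1]$ and $e\in\Sp$,
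\[
H(r)\le C\omega(r)\qquad\text{and}\qquad S_r(e)\,S_r(-e)\le Cr^{2s}\omega(r).
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:decay} to a fixed multiple of $\pm D_{he}w$, with $h>0$ small. Let $q_\pm$ be the corresponding probabilities, and let $\kappa_h(t)=\PP(D_{he}w(X_t,-t)=0)$. Then $q_\pm\ge\kappa_h$ and $q_++q_-=1+\kappa_h$. Since translations are continuous in $L^1$, we have $\liminf_{h\to0}\kappa_h(t)\ge\kappa(t)$. Let $h\to0$ and use Fatou's lemma.
\end{proof}

\section{Optimal regularity in space}\label{sec:space}

\subsection{Cones in the contact set}

\begin{lemma}\label{lem:cone}
There are universal constants $R_1\ge2$ and $\eps_0>0$ such that the following holds for $\eps\in(0,\eps_0]$. Let $w$ be a monotone solution in $Q_{R_1}$ with $w(0,0)=0$, $|\nabla f|\le\eps^2$ and $H(1)=1$. Assume that
\[
H(R)\le2R^\beta,\qquad S_R(e')S_R(-e')\le\eps^4R^{2\beta}\qquad\text{for all }R\ge1,\ e'\in\Sp .
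\]
Then there is $e\in\Sp$ such that $w=0$ in $Q_{1/2}\cap\{x\cdot e\le-\eps|x|\}$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} Since $H(1)=1$, the essential range of $\nabla w$ on $Q_1$ contains a unit vector $e$. If $e'\in\Sp$ and $e'\cdot e\ge\eps/4$, then $S_R(e')\ge\eps/4$ for all $R\ge1$. So $S_R(-e')\le\min\{4\eps^3R^{2\beta},2R^\beta\}$. Taking the geometric mean, we get
\begin{equation}\label{eq:almost}
\partial_{e'}w\ge-3\eps^{3/2}R^{3\beta/2}\quad\text{in }Q_R,\qquad\text{whenever }R\ge1,\ e'\cdot e\ge\eps/4 .
\end{equation}
Note that $3\beta/2<2s$.

\textbf{Step 2:} We find a point where $w$ is not small. Let $R_0$ be large and $R_1=2R_0$. Apply Lemma \ref{lem:sub} to $D_{he}w-CR_0^\beta\psi(x/R_0)$, starting at time $-2$, and let $h\to0$. If $\zeta$ is a cutoff function between $B_{3R_0/4}$ and $B_{R_0}$, we obtain
\[
1=S_1(e)\le\sup_{1\le\delta\le2}\big\|P_\delta[\zeta(\partial_ew)_+(\cdot,-2)]\big\|_{L^\infty}+CR_0^{\beta-2s}+C\eps^2 .
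\]
By \eqref{eq:almost}, $\zeta(\partial_ew)_+\le\partial_e(\zeta w)+w|\nabla\zeta|+3\eps^{3/2}R_0^{2s}$. Using \eqref{eq:mom},
\[
1\le C\sup_{B_{R_0}}w(\cdot,-2)+CR_0^{\beta-2s}+C\eps^{3/2}R_0^{2s}.
\]
Fix $R_0$ large, and then take $\eps_0$ small. By monotonicity in $t$, there are $x_1\in B_{R_0}$ and a universal $c_1>0$ with $w(x_1,t)\ge c_1$ for $t\in[-2,0]$. Also $w(0,t)=0$ for these $t$.

\textbf{Step 3:} By \eqref{eq:ell} and symmetry, there is a universal $\delta_0>0$ such that $\Sigma=\{\theta\in\Sp:\theta\cdot e\ge\delta_0\}$ satisfies $\sigma(\Sigma)\ge\lambda/4$. Let $R_2=4(R_0+2)/\delta_0$, and take $x\in B_2$, $\theta\in\Sigma$ and $t\in[-1,0]$. The directions of $x+R_2\theta-x_1$ and of $R_2\theta-x$ have $e$-component at least $\delta_0/2$. So \eqref{eq:almost} yields
\[
w(x+R_2\theta,t)\ge c_1-C\eps^{3/2},\qquad w(x-R_2\theta,t)\le C\eps^{3/2}.
\]
Since $|\nabla w|\le C$ in $Q_3$, there is a universal $r\in(0,1)$ such that, for small $\eps_0$,
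\begin{equation}\label{eq:line}
\int_{r<|\rho|<R_2}\frac{d}{d\rho}\,w(x+\rho\theta,t)\,d\rho\ge\frac{c_1}2 .
\end{equation}

\textbf{Step 4:} Fix a unit vector $e'$ with $e'\cdot e\ge\eps$, and let $G=D_{he'}w$ with $h>0$ small. Applying \eqref{eq:almost} to the direction of $e'-\frac\eps2\theta$, we get
\[
\partial_{e'}w\ge\tfrac\eps2\partial_\theta w-C\eps^{3/2}\qquad\text{in }Q_{2R_2}.
\]
Average this along the segment $[0,he']$, integrate in the direction $\theta$, and use \eqref{eq:line}. We find
\[
\int_{r<|\rho|<R_2}G(x+\rho\theta,t)\,d\rho\ge\frac{c_1\eps}8\qquad\text{for }\theta\in\Sigma .
\]
This holds for almost every $(x,t)\in Q_1$, and then for every one by continuity.

As $\sigma$ is even, it follows that $\int_{|y|>r}G_+(x+y,t)\,\nu(dy)\ge c\eps$ in $Q_1$. By \eqref{eq:almost}, the same integral of $G_-$ is at most $C\eps^{3/2}$, and $G\ge-C\eps^{3/2}$ in $Q_2$. By \eqref{eq:Dh}, $\cH G\ge-\eps^2$ in $Q_1\cap\{G<0\}$. So, for small $\eps_0$, Lemma \ref{lem:pos} applies with $\eta=C\eps^{3/2}$. We conclude that $\partial_{e'}w\ge0$ in $Q_{1/2}$. Since $w\ge0=w(0,t)$, the lemma follows.
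\end{proof}

By \eqref{eq:half} and \eqref{eq:mom}, if $w=0$ in $Q_{\rho/2}\cap\{x\cdot e\le-\eps|x|\}$ with $\rho\le1$, then
\begin{equation}\label{eq:kappa}
\kappa(t)\ge\tfrac12-C\eps^{s/2}-Ct^{1/2}\rho^{-s}\qquad\text{for all }t\in(0,1).
\end{equation}

\subsection{Growth at contact points}

\begin{proposition}\label{prop:growth}
Let $w$ be as in Theorem \ref{thm:local}, with $C_0\le1$ and $w(0,0)=0$. Then $H(r)\le Cr^s$ for all $r>0$.
\end{proposition}

\begin{proof}
Let $M_0$ be a large universal constant. We may assume that $H(r)>M_0r^s$ for some $r$. Let $r_0$ be the supremum of these radii. Since $H$ is nondecreasing and $H\le1$, we have $r_0\le M_0^{-1/s}$ and $H(r_0)=M_0r_0^s$. We use the rescalings
\[
w_\rho(x,t)=\frac{w(\rho x,\rho^{2s}t)}{\rho H(\rho)} ,
\]
whose right-hand sides have gradient at most $\rho^{2s}/H(\rho)$.

\textbf{Step 1:} By Proposition \ref{prop:ACF}, $S_r(e)S_r(-e)\le Cr^{2s}$ for all $r>0$. Hence Lemma \ref{lem:cone} applies to $w_{r_0}$ with $\eps^2=C/M_0$. If $M_0$ is large, \eqref{eq:kappa} gives $\kappa(t)\ge\frac14-Ct^{1/2}r_0^{-s}$. So $\omega(r)\le C(r/r_0)^{s/2}$ for $r\le r_0$. Using Proposition \ref{prop:ACF} again,
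\begin{equation}\label{eq:gain}
S_r(e)S_r(-e)\le\big(C_1r_0^{-s/4}r^\beta\big)^2\qquad\text{for all }r>0,\ e\in\Sp,
\end{equation}
where $C_1\ge1$ does not depend on $M_0$.

\textbf{Step 2:} For $r\le r_0$, let
\[
\Theta(r)=\sup_{R\ge r}\frac{H(R)}{r_0^{-s/4}R^\beta}\ \ge\ \Theta(r_0)=M_0 .
\]
Choose $\rho\in[r,r_0]$ at which the quotient is at least $\Theta(r)/2$. By \eqref{eq:gain}, Lemma \ref{lem:cone} applies to $w_\rho$ with $\eps^2=2C_1/\Theta(r)$. Thus, for each $r\le r_0$, there is a direction $e$ with
\begin{equation}\label{eq:cones}
w=0\quad\text{in }Q_{r/2}\cap\{x\cdot e\le-\eps(r)|x|\},\qquad\eps(r)=\big(2C_1/\Theta(r)\big)^{1/2}.
\end{equation}

\textbf{Step 3:} Fix $r<r_0$, and let $R\le r_0$ be the infimum of the radii $\rho\ge r$ with $\Theta(\rho)\le M_0(r_0/\rho)^{s/4}$. Then $H(R')\le M_0R^s(R'/R)^\beta$ for all $R'\ge R$. If $R=r$ we are done. Otherwise,
\[
\eps(\rho)\le C(\rho/R)^{s/8}\qquad\text{for }r\le\rho<R .
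\]
The function $w(Rx,R^{2s}t)/(M_0R^{1+s})$ satisfies the assumptions of Proposition \ref{prop:ACF}. Let $\tilde\kappa$ be its function $\kappa$. For $(r/R)^{2s}<t<1$, use \eqref{eq:cones} at the radius $Rt^{1/(4s)}$, together with \eqref{eq:kappa}. This gives
\[
\tilde\kappa(t)\ge\tfrac12-Ct^{s/64}-Ct^{1/4}.
\]
The errors are integrable with respect to $dt/t$. Hence $H(r)\le CM_0R^s(r/R)^s=CM_0r^s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local} and Corollary \ref{cor:global}}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Normalize $C_0=1$, and write $d(z,z')=|x-x'|+|t-t'|^{1/(2s)}$. If $z_0=(x_0,t_0)\in\overline{Q_{5/8}}$ and $w(z_0)=0$, we claim that
\begin{equation}\label{eq:point}
|\nabla w(z)|\le Cd(z,z_0)^s\qquad\text{in }\R^n\times(-1,0].
\end{equation}
For $t\le t_0$ this is Proposition \ref{prop:growth}, rescaled. For $t>t_0$, take a smooth $\chi(x)\in[0,1]$ that vanishes in $B_{3/4}$ and equals one outside $B_{7/8}$. Apply Lemma \ref{lem:sub} to $\pm D_hw-\chi$ from time $t_0$, and use $\E|X_\delta|^s\le C\delta^{1/2}$.

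Now fix $z\in Q_{1/2}$. Let $\rho\in[0,c]$ be maximal with $w>0$ in $Q_\rho(z)$. By \eqref{eq:point}, or trivially if $\rho=c$,
\[
|\nabla w(z')|\le C\big(\rho+d(z',z)\big)^s .
\]
So $\osc_{Q_r(z)}\partial_ew\le Cr^s$ for $\rho/4\le r\le c$. Let $r<\rho/4$ and let $h$ be small. Then $|\cH D_hw|\le1$ in $Q_{\rho/2}(z)$. Let $m$ be the midpoint of the range of $D_hw$ in $Q_r(z)$. Apply Lemma \ref{lem:decay} to $\pm(D_hw-m)$, rescaled to $Q_{\rho/2}(z)$. The two probabilities add up to at least one, and so
\[
\Big(\tfrac12\osc_{Q_r(z)}D_hw\Big)^2\le C\rho^{2s}(r/\rho)^{2s}=Cr^{2s}.
\]
Thus $\osc_{Q_r(z)}\partial_ew\le Cr^s$ for all $z\in Q_{1/2}$ and $r\le c$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Let $\|\phi\|_{C^4}\le1$, and extend $w$ and $f$ by zero to negative times. Theorem \ref{thm:local} applies in every cylinder and gives the bounds for $\nabla u$.

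Put $g=Lu$. The second differences $u(x+y)+u(x-y)-2u(x)$ at two points at distance $\ell$ differ by at most $C\min\{|y|^{1+s},\ell|y|^s\}$. Hence $g$ is bounded, continuous, and $C^{1-s}$ in $x$.

In $\{w>0\}$ we have $g=-\partial_tu\le0$. Almost everywhere in $\{w=0\}$ we have $\partial_tu=0$, and so $g\ge0$. Therefore
\begin{equation}\label{eq:g}
g=\mu-v,\qquad v:=\partial_tu=g_-,\qquad\mu:=g_+ ,
\end{equation}
where $v$ and $\mu$ are continuous and $\mu=0$ in $\{w>0\}$.

Apply Lemma \ref{lem:sub} to time increments of $u$, and recall that $\partial_{tt}u\ge-C$. This gives
\begin{equation}\label{eq:v}
v(\cdot,t)-C\delta\le v(\cdot,t+\delta)\le P_\delta v(\cdot,t).
\end{equation}
Finally, $P_\delta v\le v+C\E|X_\delta|^a\le v+C\delta^{a/(2s)}$.
\end{proof}

\section{Optimal regularity in time}\label{sec:time}

In this section $L=(-\Delta)^s$, $s>\frac12$, $\|\phi\|_{C^4}\le1$, and
\[
b=2-2s\in(0,1).
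\]
By adding a variable, we may assume that $n\ge2$. We use the notation \eqref{eq:g}.

Fix a point $(x_0,t_0)$ with $t_0>0$ at which $w=g=0$, and translate so that $x_0=0$. Functions written without a time variable are evaluated at $t_0$. Set
\[
M(r)=1+\sup_{R\ge r}\frac1R\sup_{B_R}|\nabla w|,\qquad N_\mu(r)=r^{-b}\sup_{B_r}\mu,\qquad N_v(r)=r^{-b}\sup_{B_r}v .
\]
These three quantities are at most $C$ for $r\ge1$.

\begin{lemma}\label{lem:resc}
We have $N_\mu(r)+N_v(r)\le CM(r)$ for all $r>0$. Moreover, let $r\le1$ and $K\ge M(r)$, and let
\[
W(x,t)=\frac{w(rx,t_0+r^{2s}t)}{Kr^2},\qquad g_W(x)=\frac{g(rx,t_0)}{Kr^b},
\]
where $w=0$ for negative times. Then $[g_W]_{C^{1-s}(B_2)}\le C$, and for $|t|\le1$,
\[
|\nabla W|\le C(1+|x|),\qquad0\le\partial_tW\le C(1+|x|)^b,\qquad[\nabla W(\cdot,t)]_{C^s(B_4)}\le C .
\]
\end{lemma}

\begin{proof}
For $t\le0$ we have $0\le W(x,t)\le W(x,0)\le(1+|x|)^2$, so the gradient bound follows from semiconvexity. For $0\le t\le1$ it then follows from Lemma \ref{lem:sub} applied to $\pm D_hW$, because $\E|X_t|\le C$.

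Let $\zeta$ be a cutoff function between $B_{16}$ and $B_{32}$, and let $\hat W=\zeta W+(1-\zeta)W(0,t)$. Since $2s>1$, $\hat W$ solves an obstacle problem in $B_8$ with $|\nabla\hat W|+|\nabla\hat f|\le C$. Theorem \ref{thm:local} gives the $C^s$ bound.

The bound for $g_W=L\hat W-\hat f$ follows as in the proof of Corollary \ref{cor:global}. As $g(0)=0$, we deduce the first claim. This gives the bound for $\partial_tW$ at $t=0$, and \eqref{eq:v} extends it to $|t|\le1$.
\end{proof}

\subsection{Quadratic growth control}
The next estimate is the core of the proof. Its point is that the constant does not depend on the number of scales involved.

\begin{proposition}\label{prop:quad}
Let $K\ge1$ and $\rho\in(0,1]$. If $N_\mu(r)\le K$ for all $r\ge\rho$, then $M(\rho)\le CK$.
\end{proposition}

\begin{proof}
Write $M=M(\rho)$, and let $\eps$ be a small universal constant. We may assume that
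\begin{equation}\label{eq:small}
1\le K\le\eps^3M .
\end{equation}
Throughout the proof, $r\in[\rho,1]$ and $C$ does not depend on $\eps$.

\textbf{Step 1: The Hessian at scale $r$.} Let $\mathsf G=c|y|^{2s-n}$ be the fundamental solution of $L$. Then
\[
D^2\mathsf G(y)=c_0|y|^{-n-b}\big((n+b)\,\theta\otimes\theta-\mathrm{Id}\big),\qquad\theta=y/|y|,\quad c_0>0 .
\]
Define
\[
A(r)=\int_{|y|>r}D^2\mathsf G(y)\,g(y)\,dy,\qquad T(r)=\int_r^\infty\frac rR\,N_v(R)\,\frac{dR}R\le CM .
\]
Approximating $u$ by functions in $C_c^\infty$, we have
\[
u(x)-u(0)-\nabla u(0)\cdot x=\int\big(\mathsf G(x-y)-\mathsf G(y)+x\cdot\nabla\mathsf G(y)\big)g(y)\,dy .
\]
The kernel is integrable because $1<2s<2$.

Let $|x|\le r$. The region $|y|<2r$ contributes at most $Cr^{2s}\sup_{B_{2r}}|g|$, both to this integral and to $r^2A(r)$. In the region $|y|>2r$ we expand the kernel to second order, with an error of at most $Cr^3|y|^{-n-b-1}$. Since $w(0)=|\nabla w(0)|=0$ and $|D^2\phi|\le C$, we obtain
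\begin{equation}\label{eq:exp}
\big|w(x)-\tfrac12A(r)x\cdot x\big|\le Cr^2\big(K+T(r)\big)\qquad\text{for }|x|\le r .
\end{equation}
In particular $|A(r)|\le CM$. Also $|A(1)|\le C$.

\textbf{Step 2: The trace controls $M$.} We have $(-\Delta)^{1-s}g=-\Delta u$. Let $\mathcal G_r$ be the Green function of $(-\Delta)^{1-s}$ in $B_r$ with pole at $0$. Since $g(0)=0$, the Poisson formula for the ball \cite{Lan72} gives
\[
r^{-b}\int_{B_r}\mathcal G_r\,\Delta u=c\int_{|y|>r}\frac{g(y)}{|y|^{n+b}}\Big(1-\frac{r^2}{|y|^2}\Big)^{-b/2}dy\le c'\tr A(r)+CK .
\]
Here we used that $\tr A(r)=c_0b\int_{|y|>r}g\,|y|^{-n-b}dy$, and that $g(y)\le K|y|^b$ for $|y|\ge r$. To be precise, one applies the formula to mollifications of $u$ and passes to the limit.

The function $\bar w=w+C|x|^2$ is convex and nonnegative, and $\bar w(0)=0$. As $\mathcal G_r\ge cr^{b-n}$ in $B_{r/2}$ and $\int\mathcal G_r\le Cr^b$, we get
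\[
r^{-n}\int_{B_{r/2}}\Delta\bar w\le C\big(K+(\tr A(r))_+\big).
\]
The spherical means of $\bar w$ are convex in the radius. So the mean on $\partial B_{r/2}$ is at most $Cr^{2-n}\int_{B_{r/2}}\Delta\bar w$. This bounds $\bar w$ in $B_{r/4}$, and then $\nabla\bar w$ in $B_{r/8}$. We conclude that
\begin{equation}\label{eq:trace}
M\le C\Big(K+\sup_{\rho\le r\le1}(\tr A(r))_+\Big).
\end{equation}

\textbf{Step 3: The function $v$ is not concentrated.} Let $m(r)=r^{-b}\int_{\Sp}v(r\theta)\,d\theta$. We claim that
\begin{equation}\label{eq:spread}
\int_{r_0}^{r_1}T(r)\frac{dr}r\le C\int_{r_0}^{r_1}m(r)\frac{dr}r+CM\qquad\text{for }\rho\le r_0<r_1\le1 .
\end{equation}
By Fubini's theorem, and since $N_v\le CM$ on $[\rho,\infty)$, it suffices to prove this with $N_v$ in place of $T$.

By \eqref{eq:v}, $v\le P_\delta v+C\delta$ at time $t_0$. Take $\delta=r^{2s}$ and use the bound $p_\delta(y)\le C\delta(\delta^{1/(2s)}+|y|)^{-n-2s}$. This yields
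\[
N_v(r)\le Cr^{2s-b}+C\int_0^\infty\min\Big\{\Big(\frac Rr\Big)^{n+b},\Big(\frac rR\Big)^{2s-b}\Big\}\,m(R)\,\frac{dR}R ,
\]
where $2s-b>0$. Integrate over $r\in(r_0,r_1)$ with respect to $dr/r$. The radii $R>r_1$ contribute at most $CM$, since there $m(R)\le CM$. So do the radii $R<r_0$, since there $m(R)\le CM(r_0/R)^b$. This proves \eqref{eq:spread}.

\textbf{Step 4: An almost monotone quantity.} On symmetric matrices, consider the scalar product
\[
\langle A,B\rangle=\tr(AB)+\frac1b\tr A\,\tr B ,
\]
with norm $\|\cdot\|$. It is chosen so that $\langle(n+b)\theta\otimes\theta-\mathrm{Id},B\rangle=(n+b)\,B\theta\cdot\theta$ for $\theta\in\Sp$.

Let $A^+$ be the projection of $A$, in this norm, onto the cone of positive semidefinite matrices. The map $A\mapsto\frac12\|A^+\|^2$ is $C^1$ with gradient $A^+$. Also $\langle A,\mathrm{Id}\rangle\le\langle A^+,\mathrm{Id}\rangle$, and so $\tr A\le C\|A^+\|$. Define
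\[
F(r)=\|A^+(r)\|-\eps\langle A(r),\mathrm{Id}\rangle,\qquad\text{so that}\qquad\big|F-\|A^+\|\big|\le C\eps M .
\]
Assume that $\|A^+(r)\|\ge\eps M$, and put $B=A^+(r)/\|A^+(r)\|$. Then
\begin{equation}\label{eq:F}
-rF'(r)=c_0(n+b)\,r^{-b}\int_{\Sp}(B\theta\cdot\theta-\eps)\,(\mu-v)(r\theta)\,d\theta .
\end{equation}

We first estimate the contribution of $\mu$. By \eqref{eq:exp} and $w\ge0$, we have $\|A-A^+\|\le C(K+T)$. If $\mu(r\theta)>0$, then $w(r\theta)=0$, and \eqref{eq:exp} gives $A\theta\cdot\theta\le C(K+T)$. For such $\theta$, by \eqref{eq:small},
\[
B\theta\cdot\theta\le\frac{C(K+T)}{\eps M}\le\eps+\frac{CT}{\eps M},
\]
provided that $\eps$ is small. Since $N_\mu\le\eps^3M$, it follows that
\[
r^{-b}\int_{\Sp}(B\theta\cdot\theta-\eps)\,\mu(r\theta)\,d\theta\le C\eps^2T(r).
\]

We now turn to $v$. The matrix $B$ is positive semidefinite and has norm one. So the set $\{\theta:B\theta\cdot\theta\le2\eps\}$ has measure at most $C\eps^{1/2}$. On this set $B\theta\cdot\theta-\eps\ge-\eps$, and outside it $B\theta\cdot\theta-\eps\ge\eps$. As $N_v\le CT$, we get
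\[
-r^{-b}\int_{\Sp}(B\theta\cdot\theta-\eps)\,v(r\theta)\,d\theta\le-\eps\,m(r)+C\eps^{3/2}T(r).
\]
Inserting both estimates in \eqref{eq:F},
\begin{equation}\label{eq:dF}
-rF'(r)\le-c\,\eps\,m(r)+C\eps^{3/2}T(r)\qquad\text{whenever }\|A^+(r)\|\ge\eps M .
\end{equation}

\textbf{Step 5: Conclusion.} By \eqref{eq:small}, $\|A^+(1)\|\le C\le\eps M$. Suppose that $\|A^+(r_0)\|>\eps M$ for some $r_0\in[\rho,1]$. Let $r_1\le1$ be the first radius above $r_0$ with $\|A^+(r_1)\|=\eps M$. Integrate \eqref{eq:dF} over $(r_0,r_1)$ and use \eqref{eq:spread}. For small $\eps$ the terms with $m$ are absorbed, and
\[
F(r_0)\le F(r_1)+C\eps^{3/2}M\le C\eps M .
\]
Hence $\|A^+\|\le C\eps M$ on $[\rho,1]$. By \eqref{eq:trace}, $M\le CK+C\eps M$. Fixing $\eps$ small, we obtain $M\le CK$.
\end{proof}

\subsection{The speed of the free boundary}

\begin{proposition}\label{prop:speed}
We have $v(0,t_0+\delta)\le C\delta^{\gamma_s}$ for all $\delta\in(0,1]$.
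\end{proposition}

\begin{proof}
Let $K_0$ be a large universal constant, fixed in Step 3. Until then, $C$ and $c$ do not depend on $K_0$. Let $\rho$ be the largest radius with $N_\mu(\rho)=K_0$, and let $\rho=0$ if there is none.

Since $|\nabla w|\le C\min\{1,t_0\}$, we have $N_\mu(r)\le CM(r)\le C$ whenever $r^{2s}\ge\min\{1,t_0\}$. So $\rho^{2s}\le\min\{1,t_0\}$.

By Proposition \ref{prop:quad}, $M(r)\le CK_0$ for all positive $r\ge\rho$. Lemma \ref{lem:resc} with $r=\max\{\rho,\delta^{1/(2s)}\}$ gives
\begin{equation}\label{eq:large}
v(0,t_0+\delta)\le CK_0\max\{\rho,\delta^{1/(2s)}\}^b .
\end{equation}
As $b/(2s)=\frac1s-1$, we are done if $\rho=0$. Assume that $\rho>0$.

\textbf{Step 1:} Define $W$ and $g_W$ as in Lemma \ref{lem:resc}, with $r=\rho$ and $K=K_0$. The bounds of that lemma hold, because $M(\rho)\le CK_0$. For $t>-1$, $W$ solves the obstacle problem with a time-independent right-hand side $f_W$, and
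\[
|\nabla f_W|\le C/K_0,\qquad D_x^2W\ge-(C/K_0)\,\mathrm{Id}.
\]
There is $x_1\in\overline{B_1}$ with $g_W(x_1)=1$. By the H\"older bound for $g_W$, there is a universal $c_1>0$ such that $W(\cdot,0)=\partial_tW(\cdot,0)=0$ in $B_{4c_1}(x_1)$.

Thus $\partial_tW(\cdot,0)\le C|\cdot-y|$ for each $y\in B_{2c_1}(x_1)$. By \eqref{eq:v} and \eqref{eq:mom}, $W(y,t)\le Ct_+^{3/2}$ for these $y$ and $|t|\le1$. Put $\xi=-x_1$. For $x\in B_{2c_1}$ and $h\in(0,1)$, semiconvexity gives
\begin{equation}\label{eq:mono}
\frac{W(x+h\xi,t)-W(x,t)}h\ge W(x,t)-W(x+x_1,t)-\frac C{K_0}\ge-Ct_+^{3/2}-\frac C{K_0}.
\end{equation}

\textbf{Step 2:} For $r\le c_1$, let $\Phi(x,t)=\int_{|y|>r}W(x+y,t)\,\nu(dy)$. We have $g_W=LW-f_W$ at $t=0$. Also $g_W(x_1)=1$, $g_W(0)=0$, and $W(y,0)\le C|y|^{1+s}$ in $B_1$. Therefore
\[
\Phi(0,0)-\Phi(x_1,0)=1-\int_{B_r}W(y,0)\,\nu(dy)-f_W(0)+f_W(x_1)\ge1-Cr^{1-s}-\frac C{K_0}.
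\]
Fix a universal $r$ such that this is at least $\frac34$ for large $K_0$.

By Lemma \ref{lem:resc}, $|\nabla\Phi|+|\partial_t\Phi|\le C$ in $B_3\times[-1,1]$. Moreover $D_x^2\Phi\ge-(C/K_0)\,\mathrm{Id}$. So there is a universal $c_2>0$ such that, for $|x|+|t|\le c_2$ and large $K_0$,
\begin{equation}\label{eq:Phi}
\frac{\Phi(x+h\xi,t)-\Phi(x,t)}h\ge\Phi(x,t)-\Phi(x+x_1,t)-\frac C{K_0}\ge\frac12 .
\end{equation}

\textbf{Step 3:} Let $\eps,R>0$ be small. For small $h>0$, consider
\[
G(x,t)=\frac{W(x+h\xi,t)-W(x,t+\eps h)}h .
\]
In $\{G<0\}$ we have $W(x,t+\eps h)>0$, and so $\cH G\ge-C/K_0$. For $|t|\le R^{2s}$, \eqref{eq:mono} and \eqref{eq:Phi} give
\[
G\ge-C\big(R^{3s}+\eps+K_0^{-1}\big)\quad\text{in }B_{R+r},\qquad\int_{|y|>r}G(x+y,t)\,\nu(dy)\ge\frac12-C\eps\quad\text{in }B_R .
\]
Choose $R$ small, then $\eps$ small and $K_0$ large. Then Lemma \ref{lem:pos} applies with $\eta=1/(4C_*)$ in $Q_R(0,t_1)$, for each $t_1\in[0,R^{2s}]$. Letting $h\to0$,
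\begin{equation}\label{eq:speed}
\eps\,\partial_tW\le\xi\cdot\nabla W\qquad\text{in }B_{R/2}\times[0,R^{2s}].
\end{equation}

\textbf{Step 4:} By \eqref{eq:speed}, $t\mapsto W(-t\xi/\eps,t)$ is nonincreasing on some interval $[0,c]$. So it vanishes there, and $\nabla W(-t\xi/\eps,t)=0$. Using \eqref{eq:speed} again, together with the $C^s$ bound for $\nabla W$,
\[
\partial_tW(0,t)\le C|\nabla W(0,t)|\le Ct^s\qquad\text{for }0\le t\le c .
\]
We scale back and use that $\gamma_s\le s$ and $2s\gamma_s\le b$. For $\delta\le c\rho^{2s}$,
\[
v(0,t_0+\delta)\le C\rho^b\big(\delta/\rho^{2s}\big)^s\le C\rho^{b-2s\gamma_s}\delta^{\gamma_s}\le C\delta^{\gamma_s}.
\]
For $\delta\ge c\rho^{2s}$, the claim follows from \eqref{eq:large}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:time}}
Since $v$ is bounded and \eqref{eq:v} holds, it suffices to show that
\[
G:=v(\cdot,\cdot+\delta)-v\le C\delta^{\gamma_s}\qquad\text{for }\delta\in(0,1].
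\]
The function $v(\cdot,0)=f_+$ is Lipschitz. So \eqref{eq:v} gives $G(\cdot,0)\le C\delta^{1/(2s)}\le C\delta^{\gamma_s}$.

Next, let $w(x,t)=0$ with $t>0$. If $w(x,t+\delta)=0$, then $G(x,t)=0$. Otherwise, let $t_0\in[t,t+\delta)$ be the last time at which $w(x,\cdot)$ vanishes. By continuity, $g(x,t_0)=-v(x,t_0)=0$. Proposition \ref{prop:speed} at $(x,t_0)$ yields $G(x,t)\le C\delta^{\gamma_s}$.

Finally, $\cH G=0$ in $\{w>0\}$, because this set increases in time. Lemma \ref{lem:sub}, applied to $G-C\delta^{\gamma_s}$, concludes the proof. \qed

\section{Optimality of the exponent}\label{sec:sharp}

In this section $n\ge2$, $s>\frac12$, $L=(-\Delta)^s$, and $0<t_1<t_2$ are fixed. We write $[v]_{\gamma;I}=\sup_x[v(x,\cdot)]_{C^\gamma(I)}$. Constants are not required to be universal.

\begin{proposition}\label{prop:fail}
Let $\frac1s-1<\gamma<\frac1{2s}$ and $k\ge4$. There is no constant $C$ such that the solutions of \eqref{eq:OP} satisfy $[\partial_tu]_{\gamma;[t_1,t_2]}\le C\|\phi\|_{C^k}$ for all $\phi\in C_c^\infty(\R^n)$.
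\end{proposition}

\begin{proof}
Assume that such a constant exists.

\textbf{Step 1:} Take $\zeta\in C_c^\infty(B_1)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{1/2}$. For $a\in[0,1]$, let $u_a$ be the solution with obstacle
\[
\phi_a=-(a+|x|^2)\,\zeta .
\]
Stopping the process when it leaves $B_1$, we see from \eqref{eq:stop} that
\begin{equation}\label{eq:expdecay}
-Ce^{-ct}\le u_a(\cdot,t)\le0 .
\end{equation}
Also $u_a=0$ outside $B_1$, and $u_a\le u_0$. Moreover $u_0<0$ in $B_{1/2}\setminus\{0\}$ at all times, since the process stays in a small ball with positive probability.

For $a>0$, let $T_a$ be the last time at which $u_a$ touches $\phi_a$ in $\overline{B_{1/2}}$. It is finite by \eqref{eq:expdecay}. If $T_a<T$, then the martingale property gives
\[
a\ge-u_a(0,T+1)\ge\E\big[-u_0(X_1,T);\ X_r\in B_{1/2}\text{ for all }r\le1\big]>0 ,
\]
and the expectation does not depend on $a$. Hence $T_a\to\infty$ as $a\to0$.

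Fix a small $a$. Write $T=T_a$, $u=u_a$, $w=u-\phi_a$ and $v=\partial_tu$. Apply the assumed estimate to $\phi_a(\cdot/\ell)$, where $\ell^{2s}T=(t_1+t_2)/2$. We obtain
\begin{equation}\label{eq:Theta}
[v]_{\gamma;[T-1,T+1]}\le\Theta:=CT^{k/(2s)} .
\end{equation}

\textbf{Step 2:} We show that the last contact is nondegenerate. We use the interior estimates for $(-\Delta)^s$, $s>\frac12$ (see \cite[Section 2.4]{FeRo24}):
\[
\|h\|_{C^{2s+\alpha}(B_{1/2})}\le C\big(\|Lh\|_{C^\alpha(B_1)}+\|h\|_{L^\infty(\R^n)}\big),
\]
valid for $\alpha\ge0$ with $2s+\alpha\notin\mathbb N$.

For $t\ge T$ we have $Lu=-v$ in $B_{1/2}$. For $\delta\in(0,1]$, let $v_\delta=(u(\cdot,T+\delta)-u(\cdot,T))/\delta$. By \eqref{eq:Theta},
\[
|v_\delta-v(\cdot,T)|\le\Theta\delta^\gamma,\qquad|Lv_\delta|\le\Theta\delta^{\gamma-1}\quad\text{in }B_{1/2}.
\]
So $\|v_\delta\|_{C^{2s}(B_{1/4})}\le C\Theta\delta^{\gamma-1}$. Choosing $\delta=|y|^{2s}$, the second differences of $v(\cdot,T)$ with step $y$ are at most $C\Theta|y|^{2s\gamma}$. Hence $\|v(\cdot,T)\|_{C^{2s\gamma}(B_{1/5})}\le C\Theta$, and then
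\[
\|u(\cdot,T)\|_{C^{2s+2s\gamma}(B_{1/8})}\le C\Theta .
\]

Here $2s+2s\gamma\in(2,3)$. The constant $\Theta$ is polynomial in $T$, while \eqref{eq:expdecay} is exponential. By interpolation, $|D^2u(\cdot,T)|\le1$ in $B_{1/8}$ if $a$ is small. Thus $D^2w(\cdot,T)\ge\mathrm{Id}$ there.

Let $x_*\in\overline{B_{1/2}}$ be a contact point at time $T$. By \eqref{eq:expdecay}, $x_*\in B_{1/16}$. It follows that
\[
w(x,T)\ge\tfrac12|x-x_*|^2\qquad\text{in }B_{1/8}.
\]
On the other hand, if $w(x,T-r)=0$ with $0<r\le1$, then $v(x,T-r)=0$, and \eqref{eq:Theta} gives $w(x,T)\le\Theta r^{1+\gamma}$. Therefore
\begin{equation}\label{eq:thin}
\{w(\cdot,T-r)=0\}\cap B_{1/8}\subset\big\{|x-x_*|\le(2\Theta)^{1/2}r^{\alpha}\big\},\qquad\alpha:=\frac{1+\gamma}2>\frac1{2s}.
\end{equation}

\textbf{Step 3:} Almost surely, $|X_r|/r^\alpha\to\infty$ as $r\to0$. This is a classical rate of escape \cite{Tak64}, and we recall the proof. Since $n>2s$, the process started at $x$ hits $B_\varrho$ with probability at most $(\varrho/|x|)^{n-2s}$. So it hits $B_\varrho$ after time $r$ with probability at most $C(\varrho\,r^{-1/(2s)})^{n-2s}$. Now apply the Borel--Cantelli lemma along dyadic times.

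By \eqref{eq:thin}, there is $r_0\in(0,1)$ such that the event
\[
\mathcal E=\big\{w(x_*+X_r,T-r)>0\ \text{ for all }r\in(0,r_0]\big\}
\]
has positive probability. Let $\eps>0$. On $\mathcal E$, the path $(x_*+X_r,T+\eps-r)$ stays in $\{w>0\}$ for $0\le r\le r_0$. Along this path, the forward time increments of $u$ are nonnegative martingales until the first contact. Passing to the limit in the increments, and then letting $\eps\to0$, we get
\begin{equation}\label{eq:contra}
0=v(x_*,T)\ge\E\big[v(x_*+X_{r_0},T-r_0);\,\mathcal E\big].
\end{equation}

However, $v>0$ in $\{w>0\}$ at the time $t=T-r_0$. Otherwise the strong maximum principle for $\partial_t+(-\Delta)^s$ gives $v(\cdot,t)\equiv0$, and so $Lu(\cdot,t)\ge0$ in $\R^n$. This is impossible, since $u(\cdot,t)$ is compactly supported and has a negative minimum. Hence the right side of \eqref{eq:contra} is positive, a contradiction.
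\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Take $\gamma_j\downarrow\frac1s-1$. The solution is positively homogeneous in the obstacle. So Proposition \ref{prop:fail} provides $\phi_j\in C_c^\infty(\R^n)$ with $\|\phi_j\|_{C^j}\le2^{-j}$, whose solutions satisfy $[\partial_tu_j]_{\gamma_j;[t_1,t_2]}>j$. Hence there are $x_j\in\R^n$, $\delta_j>0$ and $t_j',t_j''\in[t_1,t_2-\delta_j]$ with
\begin{equation}\label{eq:witness}
\big|u_j(x_j,t_j'+\delta_j)-u_j(x_j,t_j')-u_j(x_j,t_j''+\delta_j)+u_j(x_j,t_j'')\big|>j\,\delta_j\,|t_j'-t_j''|^{\gamma_j}.
\end{equation}

Let $\phi=\sum_j\phi_j(\cdot-y_j)$, and let $u$ be the corresponding solution. Let $t\le t_2$. By \eqref{eq:stop}, $|u(x_j+y_j,t)-u_j(x_j,t)|$ is at most the probability that $x_j+y_j+X_r$ meets the support of another summand for some $r\le t_2$. Choose the points $y_j$ inductively, so far apart that \eqref{eq:witness} holds for $u$ at $x_j+y_j$, for every $j$.

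Then $[\partial_tu]_{\gamma_j;[t_1,t_2]}\ge j$ for all $j$. Consequently $[\partial_tu]_{\gamma;[t_1,t_2]}=\infty$ for every $\gamma>\frac1s-1$.
\end{proof}

\end{document}
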